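\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mthm*}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{problem*}{Problem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cone}{\operatorname{cone}}

\begin{document}
\title{Explicit Steiner $t$-designs and large sets for all $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steiner $t$-designs exist for every $t$ by a theorem of P.~Keevash, but the known proofs are probabilistic and have produced no explicit example with $t>5$. In this paper, we give an explicit algebraic construction for every $t$. In fact, for a constant $c_t$ and all $n\ge 30(t+1)^5$, we partition the $(t+1)$-subsets of a set of $3^n-c_t$ points into Steiner $t$-designs. In each of them, the block through a given $t$-subset can be computed deterministically in time $2^{O(t^2)}n^{O(1)}$. A probabilistic variant shows that such partitions exist on $2^{O(t)}$ points. The previous bound, for a single Steiner $t$-design, was doubly exponential in $t$.
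\end{abstract}

\maketitle

\section{Introduction}

The construction of Steiner $t$-designs for large $t$ is among the oldest problems of design theory. When M.~Huber~\cite{Hu} discussed it in 2008, it was unknown whether a non-trivial Steiner $6$-design exists. He examined the most symmetric candidates and announced that none is block-transitive, up to one family of groups, which has since been treated in~\cite{WHL}. Existence was settled in 2014 by P.~Keevash~\cite{K1}, and further proofs were given in~\cite{GKLO,DP,K4}. All of them rest on random processes. To our knowledge, no explicit Steiner $t$-design with $t>5$ has been described, nor an explicit infinite family with $t>3$. For large sets, an explicit example is lacking already for Steiner quadruple systems (cf.~\cite{EZ}).

In this paper, we construct explicit large sets of Steiner $t$-designs with block size $t+1$, for every $t$ (Main Theorem, Section~\ref{explicit}). For instance, we obtain $6$-$(3^n-64,7,1)$ designs for all $n\ge 504210$. The construction involves no random choice and uses no earlier existence theorem. For fixed $t$, a block can be found in time polynomial in the logarithm of the number of points.

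We also show that such large sets exist on at most $C^t$ points, for an absolute constant $C$ (Theorem~\ref{small}, Section~\ref{exponential}). This lowers the upper bound on the order of the smallest non-trivial Steiner $t$-design from doubly to singly exponential.

\section{Combinatorial Designs}\label{designs}

A \emph{$t$-$(v,k,\lambda)$ design} consists of a set $X$ of $v$ \emph{points} and a set of $k$-subsets of $X$, the \emph{blocks}, such that every $t$-subset lies in exactly $\lambda$ blocks. It is a \emph{Steiner $t$-design} if $\lambda=1$, and a Steiner $t$-design is \emph{non-trivial} if $t<k<v$. A \emph{large set} is a partition of all $k$-subsets of $X$ into $t$-$(v,k,\lambda)$ designs. General references are~\cite{BJL,CD}. From now on,
\[t\ge2\qquad\text{and}\qquad k=t+1,\]
so that a large set of Steiner $t$-designs has $v-t$ members. All constants implied by the $O$-notation are absolute.

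We identify a finite set with the product of its elements, regarded as commuting indeterminates. An integer combination $J$ of sets is then a polynomial. We write $J(S)$ for the coefficient of $S$, put $\|J\|=\sum_S|J(S)|$, and write $J\ge0$ if no coefficient is negative. Let $\partial$ be the sum of all partial derivatives. It maps a set to the sum of its subsets with one element fewer, and it commutes with substituting indeterminates for indeterminates. Put $\deg_J(R)=\sum_{S\supseteq R}J(S)$. If $J$ is a combination of $a$-sets, then
\begin{equation}\label{deg}
\frac{\partial^{a-j}J}{(a-j)!}=\sum_{|R|=j}\deg_J(R)\,R\qquad(0\le j\le a).
\end{equation}

To describe large sets, we use \emph{elements} of two \emph{sorts}, points and \emph{colours}. A \emph{cell} is a set of $k$ points and one colour. A \emph{face} is a cell with one element removed; it consists either of $k$ points, or of $t$ points and a colour. For a set $X$ of points and a set $\Gamma$ of colours, let $K(X,\Gamma)$ be the sum of all faces in $X\cup\Gamma$.

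\begin{lem}\label{cells}
Let $\mathcal B\ge0$ be an integer combination of cells in $X\cup\Gamma$ with $\partial\mathcal B=K(X,\Gamma)$. Then the families $\{B:\mathcal B(B\cup\{\gamma\})>0\}$, $\gamma\in\Gamma$, form a large set of Steiner $t$-designs on $X$.
\end{lem}

\begin{proof}
Every face lies in exactly one cell of $\mathcal B$. So every $k$-set of points receives one colour, and every $t$-set lies in one $k$-set of each colour.
\end{proof}

\section{Basic Properties and Existence Results}\label{basics}

An integer combination $J$ of $t$-sets of points is \emph{divisible} if $k-|R|$ divides $\deg_J(R)$ whenever $|R|\le t$. An integer combination of faces can be written as $J=J_*+\sum_\gamma\gamma J_\gamma$, where $\gamma$ runs over the colours and $J_*,J_\gamma$ involve only points. We call it \emph{balanced} if every $J_\gamma$ is divisible and $\partial J_*=\sum_\gamma J_\gamma$. The balanced combinations form an additive group.

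\begin{prop}\label{balanced}
\begin{enumerate}
\item[(a)] If $Q$ is a cell, then $\partial Q$ is balanced.
\item[(b)] If $|\Gamma|=|X|-t$ is coprime to $k!$, then $K(X,\Gamma)$ is balanced.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), note that $\partial(\gamma B)=B+\gamma\,\partial B$ and that $\deg_{\partial B}(R)$ is $k-|R|$ or $0$. For (b), put $v=|X|$. Every $t$-set lies in $v-t=|\Gamma|$ sets of size $k$. The identity $(v-t)\binom{v-j}{t-j}=(k-j)\binom{v-j}{k-j}$ shows that $k-j$ divides $\binom{v-j}{t-j}$.
\end{proof}

We recall the two principal existence theorems for comparison. Neither is used below. The first has a constructive proof~\cite{Te}, but its index is very large.

\begin{thm}{\em (Teirlinck 1987).}
Let $\lambda=(k!)^{2t+1}$. If $v>t$ and $v\equiv t\pmod\lambda$, then there is a large set of $t$-$(v,k,\lambda)$ designs.
\end{thm}

The second is a special case of results in~\cite{K1,K3}, which hold for every block size.

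\begin{thm}{\em (Keevash 2014, 2018).}
If $v-t$ is coprime to $k!$ and $v$ is sufficiently large in terms of $t$, then there is a $t$-$(v,k,1)$ design, and even a large set of such designs.
\end{thm}

For a single design, the proof in~\cite{K4} gives the threshold $(4k)^{3240k^3(2k)^t}$. Explicit constructions are known for approximate designs: R.~Graham and N.~Sloane~\cite{GS} used the $k$-subsets of an abelian group with a given sum, and N.~Kuzjurin~\cite{Ku} treated larger blocks. We answer both parts of the following question affirmatively.

\begin{problem*}
Can non-trivial Steiner $t$-designs be constructed explicitly for every $t$? Do they exist on $2^{O(t)}$ points?
\end{problem*}

\section{Approach via Zero Sums}\label{approach}

We start from the Graham--Sloane construction in a vector space over $\F_3$ and repair it. The plan of correcting an algebraic template by an integral solution and local exchanges is due to Keevash~\cite{K1}. Here the template is almost perfect, so no approximate random construction is needed. Moreover, its defect splits into balanced pieces, one for each subspace of dimension at most $t$.

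Let $W$ be a vector space over $\F_3$. Each $w\in W$ gives two \emph{elements over $W$}, a point and a colour, both with \emph{value} $w$. For an element $x$ and a vector $s$, we obtain $x+s$ by adding $s$ to the value and keeping the sort. For a set $S$ of elements, $\sigma(S)$ is the sum of their values. A cell $Q$ is \emph{zero-sum} if $\sigma(Q)=0$.

Let $P$ be the product of all primes up to $t+2$ other than $3$. Then $t\le P\le4^{t+2}/3$, by Bertrand's postulate and the standard bound on the product of primes. Let $d$ be least with $3^d>P$, and write
\[V=\F_3^n=V_0\oplus V',\qquad V_0=\F_3^d,\qquad V'=\F_3^{n-d}.\]
Let $D$ and $D'$ consist of the lexicographically first $P-t$ and $P$ vectors of $V_0$, respectively. Let $X$ be the set of points with values in $V\setminus D$, and $\Gamma$ the set of colours with values in $V\setminus D'$. Thus
\[v=|X|=3^n-P+t,\qquad|\Gamma|=v-t.\]

Let $\mathcal T$ be the sum of all zero-sum cells in $X\cup\Gamma$. A face lies in at most one of them, so
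\[L=K(X,\Gamma)-\partial\mathcal T\]
is the sum of the uncovered faces. We also regard $L$ as a set. A face $F$ without a colour belongs to $L$ precisely if $-\sigma(F)\in D'$. A face $F$ with a colour belongs to $L$ precisely if $-\sigma(F)$ lies in $D$ or is the value of a point of $F$.

By a \emph{repair} we mean a pair $\Psi^+,\Psi^-\ge0$ of integer combinations of cells in $X\cup\Gamma$ such that $\partial\Psi^+-\partial\Psi^-=L$ and $\Psi^-$ is a sum of \emph{distinct zero-sum} cells. Given a repair, Lemma~\ref{cells} applies to
\begin{equation}\label{final}
\mathcal B=(\mathcal T-\Psi^-)+\Psi^+.
\end{equation}

The \emph{span} of a set of elements over $V$ will mean the subspace of $V'$ generated by the $V'$-components of their values. For $U\le V'$, let $L_U$ be the sum of the faces in $L$ with span $U$.

\begin{prop}\label{pieces}
\begin{enumerate}
\item[(a)] Any $t$ elements of a face in $L_U$ have span $U$. In particular, $L_U=0$ if $\dim U>t$.
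\item[(b)] Any $t$ elements lie together in at most $2P$ faces of $L$.
\item[(c)] Every $L_U$ is balanced.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By the description of $L$, the $V'$-components of the $k$ elements of $F\in L$ satisfy a linear relation in which every coefficient is $1$ or $2$.

(b) A set of $t$ points extends to a face of $L$ by at most $|D'|=P$ points and at most $|D|+t=P$ colours. A set of $t-1$ points and a colour extends by at most $|D|+(t-1)+1=P$ points.

(c) Let $X_U$ and $\Gamma_U$ consist of the members of $X$ and $\Gamma$ with values in $V_0\oplus U$. Then $|\Gamma_U|=|X_U|-t=3^{d+\dim U}-P$ is coprime to $k!$. A zero-sum cell of $\mathcal T$ with a face in $X_U\cup\Gamma_U$ lies entirely in this set. If $\mathcal T_U$ denotes the sum of these cells, we have therefore
\[\sum_{U_1\le U}L_{U_1}=K(X_U,\Gamma_U)-\partial\mathcal T_U.\]
The right side is balanced by Proposition~\ref{balanced}. The assertion follows by induction on $\dim U$.
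\end{proof}

Next we solve $\partial\Phi=L_U$ in integers of either sign. That divisibility suffices for integral designs is a theorem of Graver and Jurkat~\cite{GJ} and Wilson~\cite{Wi}. We need to control which sets occur, and so we give a formula.

\begin{lem}\label{appell}
There are $Y_0=1,Y_1,\dots,Y_k$, where $Y_i$ is an integer combination of $i$-subsets of $\{z_1,\dots,z_{2i-1}\}$, such that $\partial Y_i=iY_{i-1}$ and $\|Y_i\|\le3^{i^2}$ for $i\ge1$.
\end{lem}

\begin{proof}
Let $Y$ be a rational combination of $i$-subsets of $\Omega=\{z_1,\dots,z_{2i-1}\}$. An $i$-set $Q$ is the only one disjoint from $\Omega\setminus Q$. Inclusion and exclusion thus gives $Y(Q)=\sum_{R\subseteq\Omega\setminus Q}(-1)^{|R|}\deg_Y(R)$. By~\eqref{deg}, these degrees are determined by $\partial Y$. So $\partial$ is injective, and it is bijective because $\binom{2i-1}{i}=\binom{2i-1}{i-1}$.

Define $Y_i$ recursively as the rational solution of $\partial Y_i=iY_{i-1}$. Then $\partial^{i-j}Y_i/(i-j)!=\binom ijY_j$, whence
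\[Y_i(Q)=\sum_{R\subseteq\Omega\setminus Q}(-1)^{|R|}\binom{i}{|R|}Y_{|R|}(R).\]
By induction, $Y_i$ is integral and $\|Y_i\|\le4^{i-1}2^i3^{(i-1)^2}\le3^{i^2}$.
\end{proof}

Let $H$ be a combination of $t$-sets of points, and let $z_1,\dots,z_{2k-1}$ be further points. Define
\begin{equation}\label{cone}
\cone(H)=\sum_{j=0}^t(-1)^{t-j}A_jY_{k-j},\qquad
A_j=\frac{\partial^{t-j}H}{(k-j)!}=\sum_{|R|=j}\frac{\deg_H(R)}{k-j}\,R.
\end{equation}
We have $\partial A_0=0$ and $\partial A_j=(k-j+1)A_{j-1}$. Hence the derivative telescopes to $\partial\cone(H)=A_tY_0=H$. This uses only $Y_0=1$ and $\partial Y_i=iY_{i-1}$. If $H$ is divisible, then $\cone(H)$ is integral.

\begin{prop}\label{integral}
Let $J=J_*+\sum_\gamma\gamma J_\gamma$ be balanced. Take $2k$ \emph{cone elements} not occurring in $J$, namely points $z_1,\dots,z_{2k-1}$ and a colour $\gamma_0$. Then
\begin{equation}\label{phi}
\Phi=\gamma_0J_*+\sum_\gamma(\gamma-\gamma_0)\cone(J_\gamma)
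\end{equation}
is an integer combination of cells with $\partial\Phi=J$ and $\|\Phi\|\le2^k3^{k^2}\|J\|$. Each of its cells consists of a subset of a face occurring in $J$, together with cone elements.
\end{prop}

\begin{proof}
We have $\partial\Phi=J_*+\gamma_0\partial J_*+\sum_\gamma(\gamma-\gamma_0)J_\gamma=J$. The other statements follow from~\eqref{cone}, where $\sum_j\|A_j\|\le2^t\|H\|$.
\end{proof}

We now turn the negative terms into distinct zero-sum cells, working in a larger vector space. To introduce a \emph{fresh} element means to adjoin a new basis vector to the space and to take an element with this value. For a cell $N$ and a function $c\colon N\to\F_3$, put
\[N(c)=\{x+c_x\sigma(N):x\in N\}.\]
The first two steps of the next proof are simple cases of Keevash's splitting and elimination~\cite{K1,K4}; see also~\cite{DKP}. The third is a ternary version of his octahedral switch~\cite{K1,K2}.

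\begin{prop}\label{exchange}
Let $\Phi=\sum_g\varepsilon_gQ_g$, where $\varepsilon_g=\pm1$ and the $Q_g$ are cells over $W$, not necessarily distinct. Suppose that $\partial\Phi\ge0$. After introducing at most $(k+1)^2$ fresh elements for each term, one obtains a set $\mathcal N$ of cells and integer combinations $\Psi^+,\Psi^-\ge0$ of cells such that the following holds:
\begin{enumerate}
\item[(a)] $\partial\Psi^+-\partial\Psi^-=\partial\Phi$.
\item[(b)] Each $N\in\mathcal N$ consists of a subset of some $Q_g$ and at least two fresh elements.
\item[(c)] $\Psi^-$ is the sum of the $N(c)$ with $N\in\mathcal N$ and $\sum_xc_x=-1$. These are pairwise distinct zero-sum cells.
\item[(d)] Each cell of $\Psi^+$ either has the form $N(c)$ with $N\in\mathcal N$, or consists of a subset of some $Q_g$ and fresh elements.
\end{enumerate}
\end{prop}

\begin{proof}
We modify $\Phi$ in three steps without changing $\partial\Phi$. Note that $\partial$ annihilates every product of differences of indeterminates.

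\smallskip
$\bullet$ \emph{Splitting.} For each $g$ and each $x\in Q_g$, introduce a fresh element $x^g$ of the same sort as $x$. Subtract the product
\begin{equation}\label{split}
\varepsilon_g\prod_{x\in Q_g}(x-x^g).
\end{equation}
This cancels $\varepsilon_gQ_g$. A resulting term with $i\ge1$ fresh elements has sign $\varepsilon_g(-1)^{i+1}$. Call it \emph{near} if $i=1$.

\smallskip
$\bullet$ \emph{Elimination.} Let $F$ be a face over $W$. The signs of the near terms containing $F$ add up to $(\partial\Phi)(F)\ge0$. So we may match the first, second, \dots\ negative one with the first, second, \dots\ positive one. In a matched pair $+Fx$, $-Fy$, the elements $x$ and $y$ have the same sort. For each such pair and each $u\in F$, introduce a fresh element $u'$ of the sort of $u$. Subtract the product
\begin{equation}\label{elim}
(x-y)\prod_{u\in F}(u-u'),
\end{equation}
which cancels the pair. Let $\mathcal N$ be the list of negative terms that remain. It satisfies (b), and the number of fresh elements is as stated.

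Write $f(N)$ for the set of fresh elements of $N$. We claim that for terms $N,N'\in\mathcal N$ and $z\in f(N)$, $z'\in f(N')$:
\begin{enumerate}
\item[(i)] if $f(N)=f(N')$, then $N$ and $N'$ are the same term;
\item[(ii)] $f(N)\setminus\{z\}\ne f(N')$;
\item[(iii)] if $N\setminus\{z\}=N'\setminus\{z'\}$, then $N$ and $N'$ are the same term.
\end{enumerate}
An element $u'$ occurs in just one of the products. Two elements introduced in the splitting step occur together only in terms of one product~\eqref{split}. So any two fresh elements of a term determine the product from which it comes. Within a product, a term is determined by its fresh elements, and two terms differing in just one factor have opposite signs. This proves (i) and (ii). It also proves (iii), unless the only fresh element in the common face is some $x^g$.

In that case $N$ and $N'$ have two fresh elements each. Such a negative term can come from~\eqref{split} only if $\varepsilon_g=1$. It can come from~\eqref{elim} only if $x^g$ plays the role of $y$, and then $\varepsilon_g=-1$. Since $x^g$ belongs to at most one matched pair, $N$ and $N'$ again come from the same product, and (iii) follows.

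\smallskip
$\bullet$ \emph{Switching.} Let $N\in\mathcal N$ and $s=\sigma(N)$. The vector $s$ has coefficient $1$ at two or more fresh basis vectors. Hence no difference of two values in $N$ equals $\pm s$, and the triples $\{x,x+s,x-s\}$, $x\in N$, are disjoint. For $a\in\F_3$, let $C_a(N)$ be the sum of the cells $N(c)$ with $\sum_xc_x=a$. Then $\partial C_a(N)$ is the sum of all faces meeting $k$ of these $k+1$ triples, and so does not depend on $a$.

Add $C_0(N)-C_{-1}(N)$ for every $N\in\mathcal N$. As $N$ occurs in $C_0(N)$, the result is $\Psi^+-\Psi^-$ with $\Psi^-=\sum_NC_{-1}(N)$ and $\Psi^+\ge0$. Thus (a) and (d) hold. The cells of $\Psi^-$ are zero-sum, because $\sigma(N(c))=(1+\sum_xc_x)s$.

It remains to show that $B=N(c)$ determines $N$; then it also determines $c$, by the disjointness of the triples. Consider the fresh basis vectors that have a non-zero coefficient in some value in $B$. The basis vector of $z\in f(N)$ is missing precisely when $c_z=-1$ and $c_x=0$ for all $x\ne z$. Call $(N,c)$ \emph{special} if this happens for some $z$. Thus $B$ exhibits the set $f(N)\setminus\{z\}$ in the special case, and $f(N)$ otherwise. By (i) and (ii), two representations of $B$ with different $N$ would both have to be special. But in the special case $B=(N\setminus\{z\})\cup\{z-s\}$, and $z-s$ is the only element of $B$ with a coefficient $-1$ at a fresh basis vector. So $B$ determines $N\setminus\{z\}$, and (iii) applies.
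\end{proof}

We record that the procedure is local. The \emph{children} of the term $\varepsilon_gQ_g$ are the cells arising from its product~\eqref{split}, from the products~\eqref{elim} of its near terms if $\varepsilon_g=-1$, and from switching any of these cells. Every cell of $\mathcal N$ and $\Psi^\pm$ is a child of some term, and each term has $2^{O(t)}$ children. The values in a child are combinations of at most $k+1$ vectors, each of them fresh or a value in $Q_g$. A fresh basis vector occurs in the children of at most two terms.

\section{Explicit Steiner $t$-Designs}\label{explicit}

We now state our main result.

\begin{mthm*}
Let $t\ge2$, and let $P$ be the product of the primes up to $t+2$ other than $3$. For every $n\ge30(t+1)^5$, the construction below gives a large set of
\[t\text{-}(3^n-P+t,\;t+1,\;1)\]
designs. A deterministic algorithm with running time $2^{O(t^2)}n^{O(1)}$ finds the block of a given design through a given $t$-subset, and also the design to which a given $(t+1)$-subset belongs.
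\end{mthm*}

For $t=3$ this gives large sets of Steiner quadruple systems of order $3^n-7$, and for $t=6$ the order is $3^n-64$. Unions of members of the large set are $t$-$(v,t+1,\lambda)$ designs for every $\lambda\le v-t$.

The results of Section~\ref{approach} repair each $L_U$ separately, with the help of additional basis vectors. These vectors must now be placed in $V'$ so that no zero-sum cell is removed twice. We shall see that the span of a cell removed for $U$ has dimension greater than $\dim U$. Hence the following proposition is what is needed. Its proof combines the linearized polynomials of Gabidulin codes~\cite{Ga,KK} with a domination rule of the kind found in Sch\"utte's problem on tournaments~\cite{Er}.

We identify $\F_{3^m}$ with $\F_3^m$ by means of the irreducible polynomial produced by Shoup's algorithm~\cite{Sh}. In characteristic $3$, this algorithm and Berlekamp's root-finding algorithm~\cite{Be} are deterministic and take polynomial time.

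\begin{prop}\label{enlarge}
Let $\ell\ge2k^2m+t$ and $3^m\ge(\ell+1)^{3k}$. To every subspace $U\le\F_3^\ell$ of dimension at most $t$ one can assign an injective $\F_3$-linear map $\zeta_U\colon\F_{3^m}\to\F_3^\ell$ such that the following holds:
\begin{enumerate}
\item[(a)] The sum $\widehat U=U+\zeta_U(\F_{3^m})$ is direct.
\item[(b)] If $U_1\ne U_2$, then $\dim(\widehat U_1\cap\widehat U_2)\le\max(\dim U_1,\dim U_2)$.
\item[(c)] The map $\zeta_U$ can be computed in time $2^{O(t)}\ell^{O(1)}$. Given a subspace $E$ of dimension at most $k$, one can list within the same time at most $3^k$ subspaces, among which is every $U$ with $E\le\widehat U$ and $\dim U<\dim E$.
\end{enumerate}
\end{prop}

\begin{proof}
The first $h=2km$ coordinates of a vector form its \emph{head}, which we read in $(\F_{3^m})^{2k}$. For $\nu\in\F_{3^m}$, put
\[\Lambda_\nu=\{(\xi,\xi\nu,\dots,\xi\nu^{2k-1}):\xi\in\F_{3^m}\}.\]
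Any $2k$ of these spaces are independent, by Vandermonde's determinant. Let $u_1,\dots,u_r$ be the reduced echelon basis of $U$, and let $A$ be the set of its pivot positions outside the head.

\smallskip
$\bullet$ \emph{The name of $U$.} Call a head \emph{short} if it lies in some $\Lambda_\mu\oplus\Lambda_\nu$. The indices of its non-zero components are then well defined. Let $I(U)$ be the set of all indices that arise from short heads of vectors in $U$. Among these short heads choose a maximal $\F_3$-independent set. It has at most $t$ members, which involve at most $2t$ indices. Any other short head from $U$ is a combination of them, and this relation involves at most $2t+2=2k$ of the spaces $\Lambda_\nu$. So no further index occurs, and $|I(U)|\le2t$.

Consider quadruples $(r',A',\alpha',G')$ with $0\le r'\le t$, $1\le\alpha'\le\ell$, and subsets $A',G'$ of $\{1,\dots,\ell\}$ of sizes at most $t$ and $2t$. Listing the sets in increasing order and padding them with zeros, we read such a quadruple as a number with $3t+2$ digits in base $\ell+1$. Its ternary expansion is an element of $\F_{3^m}$, which we call a \emph{name} and identify with the quadruple.

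Let $(r_i,A_i,\alpha_i,G_i)$ be the names that belong to $I(U)$. Let $G$ be the set of the $\alpha_i$, and let $\alpha$ be the least positive integer outside $G\cup\bigcup_iG_i$. Then $\alpha\le4t^2+2t+1\le\ell$. Define $\nu(U)=(r,A,\alpha,G)$. As $\alpha\notin G$, we have
\begin{equation}\label{self}
\nu(U)\notin I(U).
\end{equation}
If $\nu(U_2)\in I(U_1)$, then $\alpha(U_2)\in G(U_1)$ and $\alpha(U_1)\notin G(U_2)$. Therefore
\begin{equation}\label{anti}
\nu(U_2)\in I(U_1)\quad\text{implies}\quad\nu(U_1)\notin I(U_2).
\end{equation}

\smallskip
$\bullet$ \emph{The map $\zeta_U$.} For $y\in\F_3^\ell$, let $\pi(y)$ consist of the head and the coordinates in $A$, and let $\tau(y)$ consist of the other $e=\ell-h-|A|$ coordinates. We have $e\ge th\ge h+t$. Padding with zeros, we may regard $\pi(y)$, $\tau(y)$, and the concatenation $\theta$ of the heads of $u_1,\dots,u_r$ as members of $\F_{3^e}$.

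The $\pi(u_j)$ are independent over $\F_3$, since $\pi$ retains all pivots. So the Moore matrix $(\pi(u_j)^{3^i})$, where $0\le i<r$ and $1\le j\le r$, is non-singular. Hence there is a unique polynomial
\[p_U(x)=\theta x^{3^r}+\sum_{i<r}a_ix^{3^i}\in\F_{3^e}[x]\]
with $p_U(\pi(u_j))=\tau(u_j)$ for all $j$. Note that $r$, $A$ and $p_U$ determine $U$: the coefficient $\theta$ and the set $A$ give the $\pi(u_j)$, and then $p_U$ gives the $\tau(u_j)$.

With $\nu=\nu(U)$, let $\zeta_U(\xi)$ be the vector $y$ that has head $(\xi,\xi\nu,\dots,\xi\nu^{2k-1})$, vanishes on $A$, and satisfies $\tau(y)=p_U(\pi(y))$. This map is injective and $\F_3$-linear, and~\eqref{self} gives (a). By linearity,
\begin{equation}\label{graph}
\tau(y)=p_U(\pi(y))\qquad\text{for all }y\in\widehat U.
\end{equation}
In particular, $\pi$ is injective on $\widehat U$.

\smallskip
$\bullet$ \emph{Proof of} (b). Suppose first that $\nu(U_1)=\nu(U_2)$. Then $r$ and $A$ are the same for both subspaces, so $p_{U_1}\ne p_{U_2}$. By~\eqref{graph}, $\pi$ maps $\widehat U_1\cap\widehat U_2$ injectively into the set of roots of $p_{U_1}-p_{U_2}$. There are at most $3^r$ roots, as required.

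Now let the names differ, and suppose that (b) fails. Since $\zeta_{U_2}(\F_{3^m})$ has codimension $\dim U_2$ in $\widehat U_2$, it contains a non-zero vector $y_2\in\widehat U_1$. Write $y_2=u+y_1$ with $u\in U_1$ and $y_1\in\zeta_{U_1}(\F_{3^m})$. The head of $u=y_2-y_1$ is short and has a non-zero component in $\Lambda_{\nu(U_2)}$. Thus $\nu(U_2)\in I(U_1)$. By symmetry $\nu(U_1)\in I(U_2)$, contradicting~\eqref{anti}.

\smallskip
$\bullet$ \emph{Proof of} (c). To find $I(U)$, inspect the at most $3^t$ heads $(\eta_0,\eta_1,\dots)$ of vectors in $U$. A short head with one index has index $\eta_1/\eta_0$. If $\eta_i=\xi\nu^i+\xi'\mu^i$ has two indices, then they are the roots of $x^2-ax-b$, where $\eta_{i+2}=a\eta_{i+1}+b\eta_i$ for $i=0,1$. This linear system has determinant $\pm\xi\xi'(\mu-\nu)^2\ne0$. So the possible indices can be computed and checked. The rest of the construction is linear algebra.

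If $E\le\widehat U$ and $\dim E>r=\dim U$, then $E$ contains a non-zero vector $\zeta_U(\xi)$. Its head yields $\nu(U)$, and hence $r$ and $A$. Applying~\eqref{graph} to $r+1$ independent vectors of $E$ gives a non-singular Moore system for $p_U$, and we recover $U$. It therefore suffices to try each vector of $E$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $\ell=n-d$ and $m=\lfloor(\ell-t)/(2k^2)\rfloor$. Since $d\le2k$ and $n\ge30k^5$, we have $m\ge10k^2(k+1)$ and $m\ge n/(3k^2)\ge3k\log_3(n+1)$. So Proposition~\ref{enlarge} applies to $V'=\F_3^\ell$.

\smallskip
$\bullet$ \emph{One model for each dimension.} Let $0\le r\le t$. Identify an $r$-dimensional $U\le V'$ with $\F_3^r$ by its reduced echelon basis. Then $L_U$ becomes a sum $L_r$ of faces over $V_0\oplus\F_3^r$ which does not depend on $U$, because $D,D'\subseteq V_0$. It is balanced by Proposition~\ref{pieces}(c). Apply Proposition~\ref{integral} to $L_r$, with new basis vectors as the values of the cone elements. Then apply Proposition~\ref{exchange}, listing the terms in lexicographic order. We obtain $\Psi_r^\pm$ over a space $V_0\oplus\F_3^r\oplus Z$ with
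\[\partial\Psi_r^+-\partial\Psi_r^-=L_r.\]
Here the basis of $Z$ consists of the values of the cone elements and the fresh elements.

There are at most $2\cdot4^{t+2}3^t\le3^{3k}$ elements over $V_0\oplus\F_3^r$. So $\|L_r\|\le3^{3k^2}$, and
\[\dim Z\le2k+(k+1)^22^k3^{4k^2}\le3^{5k^2}.\]
Each cell of $\Psi_r^\pm$ involves at most $k+1$ basis vectors of $Z$. Each of its elements either occurs in $L_r$ or has a value with non-zero $Z$-component.

We claim that the values of a cell $N(c)$ of $\Psi_r^-$ generate a space of dimension at least $r+1$ modulo $V_0$. Indeed, $N$ consists of $j\le t$ elements of a face of $L_r$ and of $t+2-j$ elements whose values are distinct basis vectors of $Z$. By Proposition~\ref{pieces}(a), the former contribute dimension at least $r-(t-j)$. So the dimension for $N$ is at least $r+2$. The values of $N(c)$ together with the single vector $\sigma(N)$ generate those of $N$, which proves the claim.

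\smallskip
$\bullet$ \emph{Placing the models.} Number the basis vectors of $Z$, in order of introduction, by distinct $\omega\in\F_{3^{5k^2}}$ taken in lexicographic order. Send the vector numbered $\omega$ to $(1,\omega,\dots,\omega^{2k+1})$. This is a ternary vector of length $10k^2(k+1)\le m$, which we pad with zeros. We get a linear map $\rho\colon Z\to\F_{3^m}$ under which any $2k+2$ basis vectors remain independent.

For $U\le V'$ of dimension $r\le t$, define the linear map
\[\iota_U\colon V_0\oplus\F_3^r\oplus Z\longrightarrow V_0\oplus\widehat U\]
to be the identity on $V_0$, the above identification on $\F_3^r$, and $\zeta_U\circ\rho$ on $Z$. Let $\Psi_U^\pm$ be the image of $\Psi_r^\pm$.

By Proposition~\ref{enlarge}(a), $\iota_U$ is injective on the space generated by $V_0\oplus\F_3^r$ and any $2k+2$ basis vectors of $Z$. Hence distinct elements of the model have distinct images, and those with non-zero $Z$-component are mapped outside $V_0$. It follows that $\Psi_U^\pm$ are combinations of cells in $X\cup\Gamma$, with $\partial\Psi_U^+-\partial\Psi_U^-=L_U$. Moreover, $\Psi_U^-$ is a sum of distinct zero-sum cells, and the span of each of them is a subspace of $\widehat U$ of dimension greater than $\dim U$.

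By Proposition~\ref{enlarge}(b), no cell occurs in $\Psi_U^-$ for two different $U$. Hence $\Psi^\pm=\sum_U\Psi_U^\pm$ is a repair, and~\eqref{final} is the required large set.

\smallskip
$\bullet$ \emph{The algorithm.} Both tasks ask for the cell of $\mathcal B$ containing a given face $F$. First compute the $t+1$ models, in time $2^{O(t^2)}$. If $F\in L$, let $U$ be its span. Otherwise let $B$ be the zero-sum cell containing $F$. Apply Proposition~\ref{enlarge}(c) to the span of $B$, and test for each listed $U$ whether $B$ occurs in $\Psi_U^-$. If it never does, output $B$.

In all remaining cases we have found a subspace $U$ such that $F$ occurs in $L_U+\partial\Psi_U^-=\partial\Psi_U^+$. Output the cell of $\Psi_U^+$ that contains $F$. It belongs to $\mathcal B$ by~\eqref{final}. The total time is $2^{O(t^2)}n^{O(1)}$.
\end{proof}

\section{Steiner $t$-Designs of Exponential Order}\label{exponential}

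If the additional vectors are placed at random, a dimension linear in $t$ suffices.

\begin{thm}\label{small}
There is an absolute constant $C_0$ such that a large set of $t$-$(3^n-P+t,t+1,1)$ designs exists for all $t\ge2$ and $n\ge C_0t$. In particular, there is a non-trivial Steiner $t$-design on $2^{O(t)}$ points.
\end{thm}

We use the following form of the Lov\'asz Local Lemma, which is \cite[Lemma~5.1.1]{AS} with weights equal to twice the probabilities. Consider finitely many events, each determined by some of a family of independent random variables. Suppose that, for each event, the probabilities of all events sharing a variable with it (itself included) add up to at most $1/4$. Then with positive probability none of the events occurs.

\begin{proof}
Put $q=3^n$, and let $U$ range over the subspaces of $V'$ of dimension at most $t$. We have $|V_0\oplus U|=2^{O(t)}$. For large $C_0$ this gives $|V_0\oplus U|+2k\le q/2$.

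\smallskip
$\bullet$ \emph{Cone elements.} Independently for each $U$, choose the values of $2k$ cone elements as a uniformly random sequence of distinct vectors in $V\setminus(V_0\oplus U)$. These elements lie in $X\cup\Gamma$. Let $\mathcal S_U$ be the set of cells consisting of a subset of a face of $L_U$ and cone elements of $U$. For a set $S$ of $t$ elements, let $\Xi_S$ count the pairs $(U,Q)$ with $S\subseteq Q\in\mathcal S_U$.

To estimate the mean, suppose that $i$ specified elements of $S$ are to be cone elements. By Proposition~\ref{pieces}(b), the other $t-i$ lie in at most $2P(2q)^i/i!$ faces of $L$. Such a face determines $U$ and gives at most $2^{3k}$ cells of $\mathcal S_U$. The $i$ specified elements are cone elements of $U$ with probability at most $\binom{2k}{i}i!\,(2/q)^i$. Summing over the $2^t$ specifications gives $\mathbb E\,\Xi_S\le2^{O(t)}$.

The contributions of the various $U$ to $\Xi_S$ are independent. Since a cell has $t+2$ elements, each is at most $b=(2\cdot3^{d+t}+2k)^2=2^{O(t)}$. As $e^x\le1+2x$ on $[0,1]$, we get $\mathbb E\exp(\Xi_S/b)\le\exp(2\,\mathbb E\,\Xi_S/b)$. By Markov's inequality and a union bound over the at most $(2q)^t$ sets $S$, we can fix the cone elements so that $\Xi_S\le2^{O(t)}n$ for all $S$. Consequently, for every set $R$ of $j\le t$ elements,
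\begin{equation}\label{load}
\#\{(U,Q):R\subseteq Q\in\mathcal S_U\}\le\frac{2^{O(t)}\,n\,q^{t-j}}{(t-j)!}.
\end{equation}

\smallskip
$\bullet$ \emph{Small coefficients.} The coefficients in~\eqref{phi} may be too large, so we reduce them by local decoding, as in~\cite{Wi,K4}. Let $M=\operatorname{lcm}(1,\dots,k)=2^{O(t)}$. For a $t$-set $T$ of points, take $k$ further points whose values are new basis vectors. Apply~\eqref{cone} to $H=MT$, replacing $Y_i$ by the average of the $i$-subsets of these $k$ points. These averages also satisfy $\partial Y_i=iY_{i-1}$. The result is a combination $\Delta$ of $k$-sets with $\partial\Delta=MT$, which we call a \emph{decoder}. Up to sign, its coefficients are
\[\frac{M}{(k-j)\binom kj}=M\int_0^1x^j(1-x)^{t-j}\,dx.\]
They are integers, since the integrand is an integer polynomial of degree $t$. Also $\|\Delta\|\le4^tM$.

Fix $U$, write $L_U=J_*+\sum_\gamma\gamma J_\gamma$, and fix $\gamma\in\Gamma_U$. Reduce the coefficients of $\cone(J_\gamma)$ modulo $M$ to the range $0,\dots,M-1$, obtaining $\Theta$. Then $\partial\Theta-J_\gamma=MH'$ with $H'$ integral. Since $J_\gamma$ has coefficients $0$ and $1$, the number $H'(T)$ is non-negative and at most the number of distinct sets of $\Theta$ containing $T$. For each $T$, subtract $H'(T)$ decoders from $\Theta$, each with its own new basis vectors. The result has derivative $J_\gamma$, and we use it in place of $\cone(J_\gamma)$ in~\eqref{phi}.

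Summing over $U$ gives a signed sum $\Phi=\sum_g\varepsilon_gQ_g$ with $\partial\Phi=L$. Call an element \emph{fixed} if its value lies in $V$. We can charge each term to a pair $(U,Q)$ such that $Q\in\mathcal S_U$ contains all its fixed elements, and so that each pair is charged $2^{O(t)}$ times. Indeed, a set $B$ occurring in $\Theta$ accounts for fewer than $M$ terms of $\Theta$ and for at most $k$ decoders. We charge the corresponding terms of $\Phi$ to $\gamma B$ or $\gamma_0B$, according to their colour, and there are only $2^{O(t)}$ choices of $\gamma$. The terms of $\gamma_0J_*$ are charged to themselves.

Now apply Proposition~\ref{exchange} to $\Phi$. Call the basis vectors adjoined to $V$, for decoders or for fresh elements, \emph{variables}. By the remarks following that proposition, each cell of $\Psi^\pm$ involves at most $k+1$ variables, and each variable occurs in $2^{O(t)}$ of these cells. Every $N\in\mathcal N$ consists of $j\le t$ fixed elements and $t+2-j$ elements whose values are distinct variables. By~\eqref{load}, the number of $N\in\mathcal N$ with a given set of $j$ fixed elements is at most
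\begin{equation}\label{count}
2^{O(t)}\,n\,q^{t-j}/(t-j)!.
\end{equation}

\smallskip
$\bullet$ \emph{Placing the variables.} Replace the variables by independent uniformly random vectors of $V$, and extend linearly. The image of $\Psi^\pm$ is a repair unless one of the following events occurs:
\begin{enumerate}
\item[(A)] the image of a cell of $\Psi^\pm$ is not a cell in $X\cup\Gamma$;
\item[(B)] two distinct cells $B,B'$ of $\Psi^-$ are mapped onto the same cell.
\end{enumerate}
The fixed elements lie in $X\cup\Gamma$, and every other element receives a uniformly distributed value. Two distinct elements have the same image with probability at most $1/q$. So each event (A) has probability at most $2^{O(t)}/q$. Each event (B) has probability at most $(k+1)/q$, since an element of $B\setminus B'$ must collide with an element of $B'$. For a given $B$, we use this bound for the $2^{O(t)}$ cells $B'$ that share a variable with $B$.

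The images of the other $B'$ are independent of that of $B$. For them we show that, for every cell $\beta$ over $V$,
\begin{equation}\label{hit}
\sum_{B'}\Pr(B'\text{ is mapped onto }\beta)\le2^{O(t)}n/q.
\end{equation}
If $B'=N(c)$ is mapped onto $\beta$, we obtain a bijection $\varphi\colon N\to\beta$ such that each $x\in N$ has image $\varphi(x)-c_xs$, where $s\in V$ is the image of $\sigma(N)$. Specify $s$, the function $c\circ\varphi^{-1}$ on $\beta$, and the subset of $\beta$ corresponding to the fixed elements of $N$. There are at most $6^{t+2}q$ choices. They determine the set of fixed elements of $N$, of size $j$ say, and the restriction of $\varphi$ to it.

The number of possible $N$ is now bounded by~\eqref{count}. There are at most $(t+2-j)!$ ways to complete $\varphi$, and each determines $c$. The $t+2-j$ variables of $N$ then have prescribed images, which they take with probability $q^{-(t+2-j)}$. Multiplying these bounds gives~\eqref{hit}.

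Hence the events (A) and (B) that depend on a given variable have total probability at most $2^{O(t)}n/q$. Each event depends on at most $2k+2$ variables. For large $C_0$ and $n\ge C_0t$, we have $(2k+2)2^{O(t)}n3^{-n}\le1/4$. The Local Lemma yields a repair, and~\eqref{final} completes the proof.
\end{proof}

Our results concern block size $t+1$ and the special orders $3^n-P+t$, and the designs of the Main Theorem are far too large to be listed. We do not know whether every admissible order above some $C^t$ is attained, or whether subexponential orders are possible. For fixed $t$ and large admissible $v$, the number of $t$-$(v,t+1,1)$ designs is $((1+o(1))v/e^t)^b$, where $b$ is the number of blocks~\cite{K2}. This suggests that designs of order well below $e^t$ would require exceptional structure, but it does not prove any lower bound.

\end{document}
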